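\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[margin=30truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bp}{\mathbf{p}}
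\newcommand{\bq}{\mathbf{q}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\IndCoh}{\mathrm{IndCoh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\spec}{\mathrm{spec}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pair}[1]{\left\langle #1 \right\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
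\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Jacquet functors and categorical local Langlands correspondence]
{Jacquet functors and categorical local Langlands correspondence for $\Sp_{2n}$ and $\SO_{2n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We embed the derived category of all smooth complex representations of a $p$-adic symplectic or split odd special orthogonal group into the category of ind-coherent sheaves on its stack of $L$-parameters.
The embedding takes parabolic induction to spectral Eisenstein series, Jacquet functors to constant terms of weight zero, and the Gelfand--Graev representation to the structure sheaf.
This proves, for these groups, the categorical conjecture of Hellmann, Zhu and Ben-Zvi--Chen--Helm--Nadler.
We also show that the fibres of these sheaves recover Arthur's correspondence, including the characters of component groups.
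The key step is a computation of local cohomology, which produces affine Hecke algebras out of Artin $L$-factors.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a split reductive group over a $p$-adic field $F$, and let $P=MU$ be a parabolic subgroup with opposite $\bar P$.
By Bernstein's second adjointness, normalized induction and the normalized Jacquet functor form an adjoint pair
\[
\Ind_{\bar P}^G \colon \Rep(M) \rightleftarrows \Rep(G) \colon \Jac_P.
\]
For $G=\SO_{2n+1}$ and $G=\Sp_{2n}$, Atobe \cite{At2} computed the semisimplification of $\Jac_P(\pi)$ from the $L$-parameter of $\pi$, when this parameter is generic.
Behind this computation lies a larger question: what is the functor $\Jac_P$ itself on the Galois side?
An answer requires a local Langlands correspondence for the whole category $\Rep(G)$.
\par

Such a correspondence was predicted by Hellmann \cite{Hel}, Zhu \cite{Zh1}, Ben-Zvi--Chen--Helm--Nadler \cite{BCHN} and Fargues--Scholze \cite{FS}.
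Write $D(G)$ for the derived category of $\Rep(G)$ and $\cX_G$ for the stack of $L$-parameters.
The \textbf{categorical local Langlands conjecture}, in the form stated in \cite[Conjecture 1.1]{HSX}, asks for fully faithful functors
\[
\LL_G \colon D(G) \rightarrow \IndCoh(\cX_G)
\]
which turn parabolic induction into spectral Eisenstein series, and the Gelfand--Graev representation into the structure sheaf.
We follow Hellmann's convention on opposite parabolic subgroups.
Fully faithful functors have been constructed in the following cases:
\begin{itemize}
\item
for $\GL_n$, and for the Iwahori block of a split group, in \cite{BCHN};
\item
for representations of depth zero, by Zhu \cite{Zh2};
\item
for the Bernstein blocks with \emph{generic} supercuspidal support of classical groups and some other groups, by Helm--Solleveld--Xu \cite{HSX}, who reduce to Zhu's theorem.
\end{itemize}
Hansen--Mann \cite{HM} have a conditional proof of the stronger conjecture of Fargues--Scholze for many classical groups.
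It assumes a compatibility with geometric Eisenstein series, and it needs the Fargues--Scholze parameters to agree with the classical ones.
\vskip10pt

Our first main theorem (Theorem \ref{main1}) proves the conjecture for all Bernstein blocks of $\Sp_{2n}$ and $\SO_{2n+1}$, over every $p$-adic field.
A supercuspidal representation goes to an explicit square root of the canonical bundle of an irreducible component of $\cX_G$.
The functor $\Jac_P$ goes to the part of weight zero of the spectral constant term.
\par

Our second main theorem (Theorem \ref{main2}) says that $\LL_G$ refines Arthur's correspondence \cite{Ar}.
If $\phi$ is a parameter of good parity, for instance a discrete one, and if $\pi$ is finitely generated, then the derived fibre of $\LL_G(\pi)$ at $\phi$ is given by
\[
H^{-i}(\LL_G(\pi)|_\phi) \cong \bigoplus_\eta \eta \otimes \Ext^i_G(\pi, \pi(\phi,\eta))^*.
\]
Together, the two theorems describe the Jacquet modules of $\pi(\phi,\eta)$, without semisimplification, by the coherent cohomology of the scheme of $\phi$-stable flags (Corollary \ref{cor.jac}).
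\vskip10pt

The proof of the first theorem compares the endomorphism algebra of a progenerator of a block with that of a spectral Eisenstein series $\cS$.
We compute the constant terms of $\cS$ as local cohomology, and filter them by Bruhat cells.
Each graded piece of $\End(\cS)$ then has two natural generators, one global and one defined at generic parameters.
Their ratio is a quotient of Artin $L$-factors (Proposition \ref{spec.order}).
These ratios determine $\End(\cS)$, and after a telescoping they yield M{\oe}glin's reducibility points.
Apart from the standard theory, the inputs on the $p$-adic side are Arthur's classification, its consequences due to M{\oe}glin, and Heiermann's description of the blocks.
We use neither Bezrukavnikov's equivalence nor sheaves on $\mathrm{Bun}_G$, and we do not compare $\LL_G$ with the functors coming from them.
For the second theorem, we show that the fibres of our sheaves obey the same recursion as the Jacquet modules in \cite{At2}.
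\par

Several ingredients have close relatives in earlier work.
Bertoloni Meli--Koshikawa \cite{BK} classify the cuspidal sheaves on $\cX_G$ for general $G$.
They also prove that the Eisenstein series of these sheaves are mutually orthogonal and have endomorphisms only in degree zero.
Their results cover the qualitative content of \S \ref{s.cusp} and of Corollary \ref{orth}.
We give direct proofs, because we need the precise form of the filtration.
The idea of a spectral geometric lemma appears in \cite{CCGR, HM, BK}, and spectral intertwining operators are studied in \cite{Ch}.
Our weight estimates are of the kind used by Teleman \cite{Te}, Halpern-Leistner \cite{HL} and {\v S}penko--Van den Bergh \cite{SV}.
The use of modules of rank one to normalize Hecke algebras follows Baki{\'c}--Savin \cite{BS}.
Realizing representations by fixed flags goes back to Kazhdan--Lusztig \cite{KL}; see \cite{AMS} for a constructible version for classical groups.
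\vskip10pt

The sections are arranged in the following way.
In \S \ref{s.rep}, we collect what is needed on the $p$-adic side, and prove a rigidity lemma for Hecke algebras.
In \S \ref{s.stack}, we introduce the stack of $L$-parameters and the sheaves attached to supercuspidal representations.
The main theorems are stated and illustrated in \S \ref{s.desc}, and they are proved in \S \ref{s.pf}.

\subsection*{Notation}
The field $F$ is a finite extension of $\mathbb{Q}_p$ with residue field of order $q$.
Its Weil group and inertia group are $W_F \supset I_F$, and $\Frob$ is a geometric Frobenius element, so that $|\Frob|=q^{-1}$.
We do not distinguish an irreducible supercuspidal representation $\rho$ of $\GL_d(F)$ from its $L$-parameter.
We write $S_a$ for the $a$-dimensional irreducible representation of $\SL_2(\C)$, and $\St(\rho,a)$ for the representation with parameter $\rho \boxtimes S_a$.
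The symbols $\times$ and $\rtimes$ denote normalized induction from standard parabolic subgroups.
\par

A \textbf{classical group} is a split $\SO_{2n+1}$ or $\Sp_{2n}$ with $n \geq 0$.
From now on, $G$ is a product of general linear groups and one classical group.
This class is stable under taking Levi subgroups.
Parabolic and Levi subgroups contain a fixed split maximal torus, whose Weyl group is $W_G$.
The dual groups $\hat G \supset \hat P = \hat M \hat U$ have Lie algebras $\fg \supset \fp = \fm \oplus \fu$, and $\bar\fu$ is opposite to $\fu$.
Derived categories are stable $\infty$-categories, and all functors between sheaves are derived.

\section{Representations and Hecke algebras}\label{s.rep}
This section contains the facts on $p$-adic groups that we use, and one algebraic lemma.

\subsection{Local Langlands correspondence}
Fix compatible Whittaker data, and let $\Gamma_G$ be the compactly induced \textbf{Gelfand--Graev representation}.
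An irreducible representation is \textbf{generic} if it is a quotient of $\Gamma_G$.
By Bushnell--Henniart \cite[\S 2.2]{BH}, we have $\Jac_P(\Gamma_G) \cong \Gamma_M$.
\par

In this subsection, $G$ is classical.
For an $L$-parameter $\phi \colon W_F \times \SL_2(\C) \rightarrow \hat G$, let $S_\phi$ be its centralizer in $\hat G$, and put
\[
r_\phi(w) = \phi(w, \mathrm{diag}(|w|^{1/2}, |w|^{-1/2})).
\]
A tempered $\phi$ is determined by $r_\phi$.
We say that $\phi$ has \textbf{good parity} if $\phi = \bigoplus_i \phi_i^{\oplus m_i}$, where the $\phi_i$ are distinct, irreducible, and self-dual of the type of $\hat G$.
It is \textbf{discrete} if moreover all $m_i$ are $1$.
The centralizer of $\phi$ in the full isometry group is then $\prod_i \OO_{m_i}(\C) = \{\pm1\} \cdot S_\phi$.
An \textbf{enhancement} of $\phi$ is a character $\eta$ of this group with $\eta(-1)=1$.
It is given by signs $\eta(\phi_i)$, and we view it as a character of $S_\phi$.

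\begin{thm}[Arthur, M{\oe}glin]\label{LLC}
The irreducible tempered representations of $G(F)$ are partitioned into packets indexed by the tempered $L$-parameters, with the following properties.
\begin{enumerate}
\item
If $\phi$ has good parity, its packet consists of representations $\pi(\phi,\eta)$ indexed by the enhancements, and $\pi(\phi,\one)$ is its only generic member.
If $\phi = \phi_0 \oplus (\rho \boxtimes S_a)^{\oplus 2}$, then $\St(\rho,a) \rtimes \pi(\phi_0,\eta_0)$ is the direct sum of the $\pi(\phi,\eta)$ such that $\eta$ extends $\eta_0$.
\item
The supercuspidal representations are the $\pi(\phi,\eta)$ with $\phi$ discrete such that, for every $\rho \boxtimes S_a \subset \phi$ with $a \geq 2$, we have
\[
\rho \boxtimes S_{a-2} \subset \phi, \qquad \eta(\rho \boxtimes S_a) = -\eta(\rho \boxtimes S_{a-2}).
\]
Here $S_0=0$ and $\eta(\rho \boxtimes S_0)=1$.
\item
Let $\sigma=\pi(\phi,\eta)$ be supercuspidal and let $\rho$ be self-dual.
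Then $\rho|\cdot|^b \rtimes \sigma$ is reducible for a unique $b = b(\rho,\sigma) \geq 0$.
If $\phi$ contains some $\rho \boxtimes S_a$ with $a>0$, then $b=(a+1)/2$ for the largest such $a$.
Otherwise, $b=0$ if $\rho$ has the type of $\hat G$, and $b=1/2$ if not.
\item
If an irreducible representation has parameter $\phi$ and its supercuspidal support has parameter $\phi_M$, then $r_\phi$ and $r_{\phi_M}$ are conjugate in $\hat G$.
\end{enumerate}
\end{thm}
See \cite{Ar, At1} for (1), \cite[Theorem 3.3, Proposition 3.2]{Xu} for (2) and (3), and \cite{Xu, Mou} for (4).
We write $r_\pi$ for the conjugacy class in (4).
\par

As in \cite{At2}, $\Jac_{\rho|\cdot|^x}(\pi)$ denotes the sum of the $\pi'$ such that $\rho|\cdot|^x \boxtimes \pi'$ is a composition factor of the appropriate Jacquet module of $\pi$, counted with multiplicity.

\begin{thm}[{\cite[Lemma 4.1, Theorem 4.2 (2)]{At2}}]\label{atobe}
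Let $\phi$ have good parity, let $\rho$ be unitary, and let $x$ be real.
Then $\Jac_{\rho|\cdot|^x}(\pi(\phi,\eta))=0$ unless $2x+1$ is a positive integer and $\rho \boxtimes S_{2x+1} \subset \phi$.
Suppose that $x>0$ and that $\rho \boxtimes S_{2x+1}$ occurs exactly once in $\phi$.
Let $\phi'$ be obtained by replacing it with $\rho \boxtimes S_{2x-1}$, and let $S_\phi \rightarrow S_{\phi'}$ be the natural map.
Then
\[
\Jac_{\rho|\cdot|^x}(\pi(\phi,\eta)) = \pi(\phi',\eta')
\]
if $\eta$ is the pullback of an enhancement $\eta'$ of $\phi'$, and it is zero otherwise.
\end{thm}

\subsection{Bernstein blocks}\label{s.block}
A \textbf{cuspidal datum} $\fd=(P,\fs)$ consists of a parabolic subgroup $P=MU$ and an inertial class $\fs$ of irreducible supercuspidal representations of $M(F)$.
Thus
\[
M \cong \GL_{d_1} \times \dots \times \GL_{d_m} \times G', \qquad
\fs = [\rho_1] \times \dots \times [\rho_m] \times \{\sigma\},
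\]
where $G'$ is classical and $[\rho] = \{\rho|\cdot|^x \mid x \in \C\}$.
Let $t$ be the number of unramified characters fixing $\rho$, and put $Q=q^t$.
Then $z=Q^{-x}$ identifies $[\rho]$ with $\C^\times$.
If $[\rho]=[\rho^\vee]$, we take the base point $\rho$ to be self-dual.
The self-dual members of $[\rho]$ are then the points $\rho_\epsilon$ with $z=\epsilon \in \{\pm1\}$, and we put $b_\epsilon = b(\rho_\epsilon,\sigma)$.
\par

Let $B = \cO(\fs) = \C[z_1^{\pm1},\dots,z_m^{\pm1}]$, and let $K$ be its fraction field.
We write $f \sim g$ if $f \in B^\times g$.
The stabilizer $W$ of $\fs$ in $N_G(M)/M$ is a product of Weyl groups of types $A$ and $B$.
A root of the centre of $M$ is \textbf{relevant} if the reflection in it belongs to $W$.
The relevant roots in $U$ determine the simple reflections of $W$.
We choose the coordinates so that each factor of $W$ acts on its own set of consecutive variables in the standard way.
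A simple reflection $s$ is then a \textbf{transposition} $z_j \leftrightarrow z_{j+1}$, or the \textbf{sign change} $z_j \mapsto z_j^{-1}$ of the last variable of a factor.
In these two cases, respectively, put
\[
c_s^0 = \frac{1-Qz_j/z_{j+1}}{1-z_j/z_{j+1}}, \qquad
c_s^0 = \prod_{\epsilon=\pm1} \frac{1-\epsilon Q^{b_\epsilon} z_j}{1-\epsilon z_j}.
\]
\par

Let $M^1 \subset M(F)$ be the common kernel of the unramified characters.
Let $\Sigma_\fs$ be compactly induced from an irreducible constituent of the restriction to $M^1$ of a member of $\fs$.
Then $\End(\Sigma_\fs)=B$, and
\[
\Pi_\fd = \Ind_{\bar P}^G(\Sigma_\fs)
\]
is a finitely generated projective generator of a Bernstein block (see \cite{Re}).
The functor $\Hom(\Pi_\fd,-)$ identifies this block with the category of left modules over $\cH_\fd^\aut = \End(\Pi_\fd)^\op \supset B$.
\par

Two data $(P,\fs)$ and $(P_1,\fs)$ are \textbf{equivalent} if $P$ and $P_1$ contain the same relevant roots.
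In that case, the standard intertwining operator is a $B$-linear isomorphism between the two progenerators, since the operators of rank one for irrelevant roots are regular and invertible on all of $\fs$ (\cite[IV]{Wa}, \cite[\S 1]{Hei2}).
Any two data for the same block are equivalent after conjugation by $W_G$.

\subsection{Hecke orders}
A subring $\cH \supset B$ of $K \rtimes W$ is a \textbf{Hecke order} if, for each simple reflection $s$, it contains an element
\[
T_s \in c_s s + K \quad\text{with}\quad c_s \cdot s(c_s) \sim c_s^0 \cdot s(c_s^0),
\]
and if the products $T_w$ of these elements along reduced expressions form a left $B$-basis of $\cH$, for every choice of the expressions.
In that case $\cH \cap (K+Ks) = B+BT_s$.
Moreover, up to $B^\times$, the coefficient of $w$ in $T_w$ does not depend on the reduced expression.
A \textbf{$B$-homomorphism} is a ring homomorphism which is the identity on $B$.

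\begin{thm}[Heiermann \cite{Hei1, Hei2}]\label{hei}
The ring $\cH_\fd^\aut$ is $B$-isomorphic to a Hecke order.
\end{thm}
In Heiermann's formulation, $\cH^\aut_\fd$ is a tensor product of affine Hecke algebras in the Bernstein presentation, whose parameters are $Q$, $Q^{b_+ + b_-}$ and $Q^{|b_+ - b_-|}$.
See also the summary in \cite[\S 2.5]{BS}.
The embedding in $K \rtimes W$ is that of \cite[Proposition 5.2]{Lu}, and Lusztig's function $\mathcal{G}(\alpha)$ is $c^0_s$.
\par

Let $\cH^0$ be the subring of $K \rtimes W = \End_{K^W}(K)$ generated by $B$ and the elements $c_s^0(s-1)$.

\begin{lem}\label{order}
Let $\cH$ be a Hecke order.
\begin{enumerate}
\item
Suppose that $\cH$ preserves $B \subset K$.
Then it is generated by $B$ and the $c_s(s-1)$.
Up to $B^\times$, the function $c_s$ is obtained from $c_s^0$ by replacing $Q$ with $Q^{-1}$ in some of the factors of the numerator, possibly none.
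\item
There is $g \in K^\times$ such that $g^{-1}\cH g = \cH^0$.
\item
The group of $B$-automorphisms of $\cH^0$ modulo conjugation by $B^\times$ is a product of copies of $\{\pm1\}$, one for each pair $(s,\epsilon)$ where $s$ is a sign change and $b_\epsilon=0$.
If an automorphism extends to $K \rtimes W$ with $s \mapsto u_s s$, then its sign at $(s,\epsilon)$ is the value of $u_s$ at $z_j=\epsilon$.
\item
Let $W' \subset W$ be generated by simple reflections.
Every $B$-homomorphism from a Hecke order for $W'$ to $\cH$ is an isomorphism onto $\cH \cap (K \rtimes W')$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $T_s - T_s(1) = c_s(s-1)$ with $T_s(1) \in B$.
Applying this operator to $z_j$, we see that $c_s = e/(1-z_j/z_{j+1})$, respectively $c_s = e/(1-z_j^2)$, with $e \in B$.
The product $e \cdot s(e)$ is prescribed up to a unit, and the assertion follows from unique factorization in $B$.
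\par

(2) The fractional ideal $\cH \cdot 1 \subset K$ is $\cH$-stable.
So is the intersection of its localizations at the primes of $B^W$ of height one.
This intersection is reflexive, hence equal to $gB$ for some $g$.
Conjugation by $g$ replaces $c_s$ with $c_s \cdot s(g)/g$, and so produces another Hecke order.
Thus we may assume that we are in the situation of (1).
\par

For adjacent transpositions $s$ and $s'$, compare the leading coefficients of $T_sT_{s'}T_s$ and $T_{s'}T_sT_{s'}$.
This shows that $Q$ is replaced by $Q^{-1}$ either for all transpositions in a given factor of $W$, or for none.
In the former case, conjugate by $g = \prod_X (1-Q^{-1}X)$.
Here $X$ runs over the $z_i/z_j$ with $i<j$ in this factor, and also over the $z_iz_j$ with $i<j$ if the factor has type $B$.
Likewise, if $Q^{-b_\epsilon}$ occurs for a sign change, conjugate by $g=\prod_j (1-\epsilon Q^{-b_\epsilon}z_j)$, the product being over the variables of that factor.
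In both cases, $c_s' = c_s \cdot s(g)/g$ has the offending factor corrected and the other factors unchanged.
Moreover $c_s'-c_s \in B$, and
\[
g^{-1}c_s(s-1)g = c_s'(s-1) + (c_s'-c_s).
\]
After finitely many steps we reach $\cH^0$.
\par

(4) Invert the nonzero elements of $B^W$.
A $B$-homomorphism then extends to a map $K \rtimes W' \rightarrow K \rtimes W$ of the form $w \mapsto u_w w$, with $u_s \cdot s(u_s)=1$.
It is injective, and it sends the generator attached to $s$ to $bT_s+b'$ with $b,b' \in B$.
The condition on $c_s \cdot s(c_s)$ gives $b \cdot s(b) \sim 1$.
Hence $b$ is a unit, which proves (4).
\par

(3) By the last argument, $u_s \in B^\times$ and $c^0_s(u_s-1) \in B$.
For a transposition, $u_s$ is therefore a power of $z_j/z_{j+1}$.
For a sign change, $u_s=\pm z_j^k$, and its value at $\epsilon$ is $1$ if $b_\epsilon>0$.
If all the values are $1$, then each such $u_s$ is an even power of $z_j$.
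We can then solve the equations $s(g)/g=u_s$ simultaneously by a monomial $g$, so the automorphism is conjugation by $g$.
Conversely, take $u_s=1$ for the transpositions and $u_s \in \{\pm1,\pm z_j\}$ for the sign changes.
The elements $u_ss$ satisfy the Coxeter relations, and all the allowed signs are obtained in this way.
\end{proof}

\section{The stack of $L$-parameters}\label{s.stack}
This section sets up the Galois side.
For ind-coherent sheaves on stacks, including base change and Serre duality, we refer to \cite{DG}.

\subsection{Definition}
Let $H \subset \hat G$ be a closed subgroup with Lie algebra $\fh$.
The homomorphisms $r \colon W_F \rightarrow H$ with open kernel form a disjoint union of smooth affine varieties, with tangent spaces $Z^1(W_F,\fh)$.
For a representation $\fn$ of $H$, the invariants of $r(I_F)$ form a vector bundle $\fn^I$ on this scheme.
We denote the action of $r(\Frob)$ on it by $\Phi$.
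Let $Y_H = \{(r,N) \mid N \in \fh^I\}$ be the total space of $\fh^I$.
Its tangent bundle has a filtration with graded pieces
\begin{equation}\label{tangent}
\fh^I, \qquad \fh^I, \qquad \fh/\fh^I,
\end{equation}
which record the variations of $N$, of $r(\Frob)$, and of $r|I_F$.
Let $X_H$ be the derived zero locus of the section
\[
\xi(r,N) = (\Phi-q^{-1})N
\]
of $\fh^I$ on $Y_H$, and put $\cX_H = [X_H/H]$.
By \eqref{tangent}, this stack is quasi-smooth of virtual dimension zero, and its dualizing complex is trivial.
We write $Y_G, X_G, \cX_G$ for $Y_{\hat G}, X_{\hat G}, \cX_{\hat G}$, and similarly for $P$ and $M$.
\par

The stack $\cX_G$ is classical, and it is the usual \textbf{stack of $L$-parameters} \cite{DHKM, Hel, Zh1}.
A parameter $\phi$ defines a point $(r_\phi,N_\phi)$ of $X_G$ fixed by $S_\phi$.
At this point, $d\xi$ is surjective if and only if $L(s,\phi,\mathrm{Ad})$ is regular at $s=1$.
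In particular, $X_G$ is smooth at the tempered parameters.

\subsection{Eisenstein series and constant terms}
In the diagram
\[
\cX_M \xleftarrow{\ \bq\ } \cX_P \xrightarrow{\ \bp\ } \cX_G,
\]
the map $\bp$ is proper, and $\bq$ is quasi-smooth with $\bq^! \cong \bq^*$.
The \textbf{Eisenstein series} functor $\Eis_P = \bp_*\bq^*$ therefore preserves coherent complexes and commutes with Serre duality.
It is transitive, by base change.
Its right adjoint is the \textbf{constant term} $\CT_P = \bq_*\bp^!$, which preserves colimits.
Every sheaf on $\cX_M$ is graded by the characters of the connected centre $Z(\hat M)^\circ$.
We write $\CT^0_P$ for the summand of $\CT_P$ on which this torus acts trivially.

\subsection{Sheaves attached to supercuspidal representations}\label{s.sheaf}
Let $G$ be classical, let $\sigma=\pi(\phi,\eta)$ be supercuspidal, and put $r=r_\phi$.
For self-dual $\rho$ and $x \in \frac12\Z$, let $E_{\rho,x} = \Hom_{W_F}(\rho|\cdot|^x, r)$.
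Fix $\rho$, drop it from the notation, and put $m_x=\dim E_x$.
The space $E=\bigoplus_x E_x$ has a bilinear form which pairs $E_x$ with $E_{-x}$.
Either all occurring $x$ are integers and the form is symmetric, or none is an integer and the form is alternating.
By Theorem \ref{LLC} (2),
\begin{equation}\label{stair}
m_x - m_{x+1} = 1 \quad\text{if $x \geq 0$ and $m_x \neq 0$.}
\end{equation}
\par

Let $H_\sigma \subset \hat G$ be the centralizer of $r$, and let $V_\sigma = \{N \mid (r,N) \in X_G\}$.
Then $\fh_\sigma$ and $V_\sigma$ are the sums over $\rho$ of the spaces of skew-adjoint endomorphisms of $E$ of degrees $0$ and $1$.
Explicitly,
\[
\{\pm1\} \cdot H_\sigma = \prod_\rho \Big( \OO(E_0) \times \prod_{x>0} \GL(E_x) \Big), \qquad
V_\sigma = \bigoplus_\rho \Big( \Sym^2 E_{1/2} \oplus \bigoplus_{x \geq 0} \Hom(E_x,E_{x+1}) \Big).
\]
The group $H_\sigma$ has finitely many orbits on $V_\sigma$.
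The orbit of $N_\phi$ is open, with finite stabilizer $S_\phi$, so that $\dim V_\sigma = \dim H_\sigma$.
Define a character of $H_\sigma$ by
\[
\chi_\sigma = \prod_\rho \Big( \det(E_0)^{e_\rho} \prod_{x>0} \det(E_x)^{-1} \Big),
\]
where $(-1)^{e_\rho} = \eta(\rho \boxtimes S_1)$ when $E_0 \neq 0$.
From Theorem \ref{LLC} (2) and \eqref{stair}, we get
\begin{equation}\label{root}
\chi_\sigma|S_\phi = \eta, \qquad \chi_\sigma^2 = \det(V_\sigma)^{-1} \otimes \det(\fh_\sigma).
\end{equation}
Since $r$ is semisimple, $\cC_\sigma=[V_\sigma/H_\sigma]$ is a closed substack of $\cX_G$.
By \eqref{root}, $\chi_\sigma$ defines a square root of its canonical bundle.
We let $\cE_\sigma$ be the direct image of this line bundle on $\cX_G$.
\par

Now let $\fd=(P,\fs)$ be any cuspidal datum.
The class $[\rho_j]$ defines a connected component $[\rho_j] \times B\Gm$ of $\cX_{\GL_{d_j}}$.
The product of these components with $\cC_\sigma$ is a smooth closed substack $\cC_\fs=[C_\fs/\hat M]$ of $\cX_M$, whose ring of functions is $B$.
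Let $\cL$ be the line bundle on it given by $\chi_\sigma$, let $\cE_\fs$ be its direct image on $\cX_M$, and put
\[
\cS_\fd = \Eis_P(\cE_\fs), \qquad \cH_\fd^\spec = \End(\cS_\fd)^\op.
\]
By \eqref{root}, both $\cE_\fs$ and $\cS_\fd$ are isomorphic to their Serre duals.
\par

Equivalent data give $B$-linearly isomorphic sheaves.
Indeed, if $H=\hat M \ltimes H_u$ with $H_u$ unipotent, then every lift of $r|I_F$ to $H$ is conjugate to the one with values in $\hat M$.
So $\cX_H \rightarrow \cX_M$ depends only on the inertia invariants in $H_u$.
Over $\cC_\fs$, an irrelevant root space has no inertia invariants.
Hence $\cX_H \times_{\cX_M} \cC_\fs$ is the same for $H = \hat P$, $\hat P \cap \hat P_1$ and $\hat P_1$ when $(P,\fs)$ and $(P_1,\fs)$ are equivalent.

\section{Description of the correspondence}\label{s.desc}

\subsection{Statements}
Recall that $G$ runs over the products of general linear groups and one split $\SO_{2n+1}$ or $\Sp_{2n}$.
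Here is the first main theorem.

\begin{thm}\label{main1}
There are fully faithful, colimit-preserving functors
\[
\LL_G \colon D(G) \rightarrow \IndCoh(\cX_G),
\]
compatible with exterior tensor products, with the following properties.
\begin{enumerate}
\item
For every cuspidal datum $\fd$, we have $\LL_G(\Pi_\fd) \cong \cS_\fd$.
In particular, finitely generated representations go to bounded coherent complexes, and a supercuspidal representation $\sigma$ of a classical group goes to $\cE_\sigma$.
\item
A function $f \in \cO(\cX_G)$ acts on $\LL_G$ as the element $\pi \mapsto f(r_\pi)$ of the Bernstein centre.
\item
For every parabolic subgroup $P=MU$, there are isomorphisms of functors
\[
\LL_G \circ \Ind_{\bar P}^G \cong \Eis_P \circ \LL_M, \qquad
\LL_M \circ \Jac_P \cong \CT_P^0 \circ \LL_G.
\]
\item
We have $\LL_G(\Gamma_G) \cong \cO_{\cX_G}$.
\end{enumerate}
\end{thm}

The second main theorem compares $\LL_G$ with Arthur's correspondence.

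\begin{thm}\label{main2}
The functors in Theorem \ref{main1} can be chosen so that the following holds.
Let $G$ be classical and let $\phi$ have good parity.
Then for every finitely generated smooth representation $\pi$ and every $i$, there is a natural isomorphism of representations of $S_\phi$
\[
H^{-i}(\LL_G(\pi)|_\phi) \cong \bigoplus_\eta \eta \otimes \Ext^i_G(\pi,\pi(\phi,\eta))^*,
\]
where $\eta$ runs over the enhancements of $\phi$.
\end{thm}

Let $\cB_\phi$ be the derived fibre of $\bp \colon \cX_P \rightarrow \cX_G$ at $\phi$.
Its points are the isotropic flags of type $\hat P$ which are stable under $r_\phi$ and $N_\phi$.
Passing to the associated graded parameter gives a map $\mathrm{gr} \colon \cB_\phi \rightarrow \cX_M$.

\begin{cor}\label{cor.jac}
Let $\phi$ have good parity.
For finitely generated projective representations $\Pi$ of $M(F)$, there is an isomorphism
\[
\Hom_M\big(\Pi, \Jac_P(\pi(\phi,\eta))\big) \cong \Hom_{S_\phi}\big(H^0(\cB_\phi, \mathrm{gr}^*\LL_M(\Pi)), \eta\big),
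\]
natural in $\Pi$.
This determines the representation $\Jac_P(\pi(\phi,\eta))$ up to isomorphism.
\end{cor}
\begin{proof}
Apply Theorem \ref{main2} to $\Ind_{\bar P}^G(\Pi)$, and use Theorem \ref{main1} (3) and base change.
\end{proof}

\subsection{Examples}
\begin{ex}
Let $\rho$ be orthogonal of dimension $d$, and let $\phi=\rho \boxtimes (S_2 \oplus S_4 \oplus S_6)$ with the signs $(-,+,-)$.
Then $\sigma=\pi(\phi,\eta)$ is a non-generic supercuspidal representation of $\SO_{12d+1}(F)$, and $\rho$ may be wildly ramified.
We have
\[
H_\sigma = \GL_3 \times \GL_2 \times \GL_1, \qquad
V_\sigma = \Sym^2\C^3 \oplus \Hom(\C^3,\C^2) \oplus \Hom(\C^2,\C),
\]
and $\chi_\sigma$ is the inverse of the product of the three determinants.
Take $\rho=\one$ and $\fs=[\one] \times \{\sigma\}$, and put $y=z^{-1}$.
The leading coefficient which we shall find in $\cH^\spec_\fd$ is
\[
c_s = \frac{1-qy^2}{1-y^2} \prod_{j=1}^3 \frac{1-q^{j+1/2}y}{1-q^{1/2-j}y}.
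\]
Most factors cancel in $c_s \cdot s(c_s)$.
The remaining zeros are $z=q^{\pm7/2}$ and $z=-q^{\pm1/2}$, which are the reducibility points.
\end{ex}

\begin{ex}
Let $\phi=S_2 \oplus S_4 \oplus S_4$, and let $M=\GL_1 \times \SO_9$.
The $\phi$-stable lines form a point, of exponent $1/2$, and a projective line, of exponent $3/2$.
On the projective line, the parameter induced for $\SO_9$ is $S_2 \oplus S_2 \oplus S_4$, except at two points, where it is
$|\cdot|^{1/2}S_3 \oplus S_2 \oplus |\cdot|^{-1/2}S_3$.
These are the parameters of the tempered and the non-tempered terms of exponent $3/2$ in \cite[Example 4.6 (1)]{At2}.
\end{ex}

\section{Proof of main theorems}\label{s.pf}
Theorem \ref{main1} is proved in \S\S \ref{s.wt}--\ref{s.GG}, and Theorem \ref{main2} in \S \ref{s.fib}.

\subsection{Weights of local cohomology}\label{s.wt}
Let $Z$ be a smooth quasi-projective variety with an action of $\Gm$.
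Let $\cV$ be an equivariant vector bundle, $\xi$ an invariant section, and $Z_\xi$ its derived zero locus.
Let $Z^0$ be a union of components of the fixed locus, and let $Z^+$ be the set of points whose limit as $t \rightarrow 0$ lies in $Z^0$.
We assume that $Z^+$ is locally closed and that the limit map $Z^+ \rightarrow Z^0$ is a morphism.
It is then a bundle of affine spaces, by Bia{\l}ynicki-Birula's theorem.
\par

Over $Z^0$, the superscript $<0$ denotes the part of a bundle with negative weights.
Thus the normal bundle of $Z^+$ restricts to $(TZ)^{<0}$.
Over $Z^+$, the section $\xi$ lies in the subbundle $\cV^{\geq0}$ of vectors which have a limit.
Let $j \colon Z^+_\xi \rightarrow Z_\xi$ be its derived zero locus as a section of this subbundle, and define $Z^0_\xi$ similarly.
For an equivariant complex $\cF$ on $Z_\xi$ which is bounded below, let $R(\cF)$ be the direct image on $Z^0$ of the local cohomology of $\cF$ along $Z^+$.
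It is graded by the weights of $\Gm$.

\begin{lem}\label{loc}
\begin{enumerate}
\item
If the cohomology sheaves of $R(\cF)$ have weights $\leq m$, then the natural map from the direct image of $j^!\cF$ to $R(\cF)$ is an isomorphism in weights $\geq m$.
\item
Let $\cF$ be the restriction of an equivariant line bundle $\cL$ on $Z$, and put
\[
\cD = \det(TZ)^{<0} \otimes \det(\cV^{<0})^{-1}\,[\rk\,\cV^{<0} - \rk\,(TZ)^{<0}].
\]
On each component of $Z^0$, the weights of $R(\cF)$ are at most the weight of $\cL \otimes \cD$, and the part of that weight is $(\cL \otimes \cD)|Z^0_\xi$.
\item
Suppose moreover that $\xi$ is transverse to the zero section, so that (2) applies also to the smooth variety $Z_\xi$ with the zero bundle.
Up to sign, the two descriptions of the part of top weight differ by the isomorphism of determinants given by
\[
0 \rightarrow (TZ_\xi)^{<0} \rightarrow (TZ)^{<0} \xrightarrow{d\xi} \cV^{<0} \rightarrow 0.
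\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) The question is local on $Z^0$.
So we may assume that $Z$ is affine, that $\cV$ has a homogeneous basis, and that $Z^+$ is cut out by a regular sequence of functions $f_i$ of positive weights.
Let $A$ and $A^+$ be the Koszul algebras of $Z_\xi$ and $Z^+_\xi$.
The Koszul generators $e_k$ dual to $\cV^{<0}$ have positive weights, so $de_k=\sum_i a_{ki}f_i$ for some functions $a_{ki}$.
Adjoin to $A$ odd variables $x_i$ with $dx_i=f_i$, and even variables $y_k$ with $dy_k = e_k-\sum_i a_{ki}x_i$.
Then $A[x,y]$ is a resolution of $A^+$, and $A[x,y]/A$ is filtered by free $A$-modules on generators of positive weights.
\par

Let $J$ be the local cohomology of $\cF$ along $Z^+$, so that $j^!\cF=\Hom_A(A[x,y],J)$.
A generator of weight $l>0$ contributes the weight $k+l$ part of $J$ to the weight $k$ part of this complex.
This contribution is acyclic if $k \geq m$, which proves (1).
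\par

(2) Let $\mathcal{N}$ be the normal bundle of $Z^+$.
The local cohomology of a vector bundle $\cV'$ lies in degree $\rk\,\mathcal{N}$.
It is filtered by the order of the pole, with graded pieces $\cV' \otimes \det \mathcal{N} \otimes \Sym^k \mathcal{N}$.
The bundle $\mathcal{N}|Z^0$ and the coordinates along the fibres of $Z^+ \rightarrow Z^0$ have negative weights.
So the part of top weight is the top part of $\cV'|Z^0$, tensored with $\det \mathcal{N}$.
Apply this to the terms of the Koszul complex $\cL \otimes \bigwedge^\bullet \cV^*$.
The top part of $\bigwedge^\bullet \cV^*|Z^0$ is $\det(\cV^{<0})^{-1}[\rk\,\cV^{<0}]$ tensored with the Koszul complex of $Z^0_\xi$.
\par

(3) Locally, the components of $\xi$ are part of a system of homogeneous \'etale coordinates.
By the K\"unneth formula, we are reduced to $Z=\mathbb{A}^1$ and $\xi=x$.
There is nothing to prove unless the tangent space at $0$ has negative weight.
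In that case, the Koszul complex identifies the constant $1$ on $Z_\xi$ with $\pm x^{-1}$ in the kernel of $x$ on $\C[x^{\pm1}]/\C[x]$, as claimed.
\end{proof}

For a parabolic subgroup $P$, fix a cocharacter $\lambda$ of $Z(\hat M)$ with $\fu=\fg^{>0}$.
For the action of $\lambda$ on $Z=Y_G$, we have $Z^0=Y_M$, $Z^+=Y_P$ and $Z^+_\xi=X_P$.
The map $\bp$ is the composite of $j$ and the smooth map $[X_G/\hat P] \rightarrow [X_G/\hat G]$, whose relative dualizing complex is
\[
\omega_P = \det(\fg/\fp)^{-1}[\dim \fu].
\]
So the complex underlying $\CT_P(\cF)$ is the $\fu$-cohomology of $\Gamma(X_P, j^!\cF) \otimes \omega_P$.
This formula makes sense for all $\hat P$-equivariant $\cF$ on $X_G$.
As $\fu^*$ has negative weights, Lemma \ref{loc} (1) gives the following.

\begin{cor}\label{CTloc}
If $R(\cF) \otimes \omega_P$ has weights $\leq 0$, then so has $\CT_P(\cF)$, and the natural map $\CT_P(\cF) \rightarrow R(\cF) \otimes \omega_P$ is an isomorphism in weight zero.
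\end{cor}
This map is $\hat M$-equivariant, and it is linear over the $\lambda$-invariant functions on $Y_G$, which surject onto $\cO(Y_M)$.
It therefore determines the cohomology sheaves of weight zero of $\CT_P(\cF)$ as sheaves on $\cX_M$.

\subsection{The case of supercuspidal representations}\label{s.cusp}
Let $\fs$ be a supercuspidal inertial class for $M$.

\begin{lem}\label{ineq}
Let $\lambda$ be a cocharacter of $\hat M$ fixing a point $c \in C_\fs$.
Then the weight of
\[
\cL_c \otimes \det(T_cC_\fs)^{<0} \otimes \det(\fm^{<0})^{-1}
\]
is at most zero, with equality if and only if $\lambda$ is central in $\hat M$.
\end{lem}
\begin{proof}
In the general linear factors, $\lambda$ is central by Schur's lemma.
So we may assume that $M$ is classical, that $c \in V_\sigma$, and that $\lambda$ lies in $H_\sigma$.
Since $T_cC_\fs$ is an extension of $\fm/\fh_\sigma$ by $V_\sigma$, the weight in question is
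\[
\nu(\lambda) = \pair{\chi_\sigma,\lambda} + \pair{\det V_\sigma^{<0},\lambda} - \pair{\det \fh_\sigma^{<0},\lambda}.
\]
It is a sum over $\rho$, and we treat one $\rho$.
Write $\lambda=\sum_{k \geq 1}\lambda_k$, where $\lambda_k$ acts with weight $1$ on the part of $E$ of $\lambda$-weight $\geq k$, with weight $-1$ on the part of $\lambda$-weight $\leq -k$, and trivially on the rest.
The $\lambda_k$ lie in one closed Weyl chamber of the isometry group of $E$, so $\nu(\lambda)=\sum_k \nu(\lambda_k)$.
Hence we may assume that the weights of $\lambda$ on $E$ lie in $\{1,0,-1\}$.
\par

Let $n_x$ be the multiplicity of the weight $1$ in $E_x$.
Counting the weights $-1$ and $-2$ gives
\begin{align*}
\pair{\chi_\sigma,\lambda} &= \sum_{x>0}(n_{-x}-n_x), \\
-\pair{\det V_\sigma^{<0},\lambda} &= \sum_x n_x(m_{x+1}-n_{x+1}) + n_{-1/2}, \\
-\pair{\det \fh_\sigma^{<0},\lambda} &= \sum_x n_x(m_x-n_x) - n_0.
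\end{align*}
If $n_x \neq 0$, then by \eqref{stair} the difference $m_x-m_{x+1}$ is $1$, $0$ or $-1$ according as $x \geq 0$, $x=-1/2$ or $x \leq -1$.
So the linear terms in $\nu(\lambda)$ cancel, and
\[
\nu(\lambda) = -\frac12 \sum_x (n_x-n_{x+1})^2.
\]
This is negative unless all $n_x$ vanish.
\end{proof}

\begin{lem}\label{cuspext}
The complex $\RHom(\cE_\fs,\cE_{\fs'})$ is $B$, placed in degree zero, if $\fs=\fs'$.
Otherwise it is zero.
\end{lem}
\begin{proof}
This is clear for general linear groups.
By the K\"unneth formula, it suffices to treat two supercuspidal representations $\sigma$ and $\sigma'$ of a classical group.
If their $L$-parameters differ, the supports are disjoint.
So assume that they agree, and write $H$, $V$ and $\iota \colon \cC \rightarrow \cX_G$ for the common objects.
The character $\varepsilon=\chi_\sigma^{-1}\chi_{\sigma'}$ is trivial on $H^\circ$, and it is trivial only if $\sigma=\sigma'$.
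\par

The tangent complexes of $\cC$ and of $\cX_G$ along $\cC$ are $[\fh \rightarrow V]$ and $[\fh \rightarrow \fh \oplus V \rightarrow V]$.
So the dual of the cotangent complex $L_\iota$ is $[\fh \rightarrow V]$, placed in degrees $1$ and $2$, with differential $h \mapsto [h,N]$.
By Quillen's spectral sequence \cite[\S 6]{Qu}, $\iota^*\iota_*\cL$ has a convergent filtration with graded pieces $\Sym^k(L_\iota) \otimes \cL$.
Hence there is a spectral sequence from the cohomology of
\[
\Big( \cO(V \times V^*) \otimes \bigwedge\nolimits^\bullet \fh \otimes \varepsilon \Big)^H
\]
to $\Ext^*(\cE_\sigma,\cE_{\sigma'})$.
This is the Koszul complex of the moment map $\mu \colon V \times V^* \rightarrow \fh^*$, with a shifted grading in which the constants have degree zero.
The set $\mu^{-1}(0)$ is the union of the conormal bundles of finitely many orbits.
Its codimension is thus $\dim V=\dim \fh$, and the Koszul complex is a resolution of $A=\cO(V \times V^*)/(\mu)$.
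It remains to show that $A^{H^\circ}=\C$.
\par

We may treat one $\rho$.
Identify $V^*$ with the skew-adjoint endomorphisms $N'$ of $E$ of degree $-1$, so that $\mu=[N,N']$.
By the first fundamental theorems for $\GL$ and $\SO$, the $H^\circ$-invariants in $\cO(V \times V^*)$ are generated by two kinds of functions:
the traces on the spaces $E_x$ of words of degree zero in $N$ and $N'$, and the polarized Pfaffians of the skew-adjoint parts of such words on $E_0$.
In $A$, a nonempty word of degree zero equals $(NN')^k$ with $k>0$.
This is self-adjoint, so the Pfaffians vanish.
Moreover,
\[
\tr((NN')^k|E_x) = \tr((N'N)^k|E_{x-1}) = \tr((NN')^k|E_{x-1}) = \dots = 0.
\]
As $H^\circ$ is reductive, we conclude that $A^{H^\circ}=\C$.
\end{proof}

\subsection{The geometric lemma}
The next proposition is the Galois counterpart of the geometric lemma of Bernstein--Zelevinsky.

\begin{prop}\label{geom}
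Let $\fd'=(P',\fs')$ be a cuspidal datum, and let $P=MU$ be a parabolic subgroup.
Then $\CT^0_P(\cS_{\fd'})$ has a finite filtration whose graded pieces are the sheaves $\cS_{(M \cap wP',\, w\fs')}$ on $\cX_M$.
Here $w$ runs over the classes in $W_M \backslash W_G/W_{M'}$ such that $wM' \subset M$.
\end{prop}
\begin{proof}
Put
\[
Y' = Y_{P'} \times_{Y_{M'}} C_{\fs'}, \qquad Z = \hat G \times^{\hat P'} Y'.
\]
Then $Z$ is smooth, and the natural map $f \colon Z \rightarrow Y_G$ is projective.
On $Y'$, the section $\xi$ takes values in $\cV=(\fu')^I$.
We have $[Z_\xi/\hat G] = \cX_{P'} \times_{\cX_{M'}} \cC_{\fs'}$, and $\cS_{\fd'}$ is the direct image of $\cL|Z_\xi$.
\par

Let $\Gm$ act through the cocharacter $\lambda$ attached to $P$.
Let $Z^+_w$ be the part of $f^{-1}(Y_P)$ lying over the Bruhat cell $\hat P w \hat P'/\hat P'$.
Order the cells so that their initial unions are closed.
Then the local cohomology of $\cS_{\fd'}$ along $Y_P$ has a finite $\hat P$-equivariant filtration.
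Its graded piece $\cG_w$ is the direct image of the local cohomology of $\cL|Z_\xi$ along $Z_w^+$.
So $\CT_P(\cS_{\fd'})$ is filtered by the $\CT_P(\cG_w)$.
\par

To study one piece, conjugate $\fd'$ by $w$, so that $w=1$.
With $H=\hat P \cap \hat P'$, we have
\[
Z_w^+ = \hat P \times^{H} (Y' \cap Y_P), \qquad Z_w^0 = \hat M \times^{\hat M \cap \hat P'} (Y' \cap Y_M),
\]
and Lemma \ref{loc} applies.
Let $y \in Y' \cap Y_M$ lie over $c \in C_{\fs'}$.
By \eqref{tangent}, the weights of $T_yZ$ are those of
\[
\fg/\fp' \oplus T_cC_{\fs'} \oplus \fu' \oplus (\fu')^I.
\]
Hence the weight of $\cL \otimes \cD \otimes \omega_P$ at $y$ is the one in Lemma \ref{ineq} for $M'$.
By Corollary \ref{CTloc}, $\CT_P(\cG_w)$ has weights $\leq 0$.
The weight zero can occur only if $\lambda$ is central in $\hat M'$, that is, if $M' \subset M$.
\par

Suppose that this is so.
Let $j_w \colon (Z^+_w)_\xi \rightarrow Z_\xi$ and $f^+ \colon (Z^+_w)_\xi \rightarrow X_P$ be the natural maps.
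Adjunction gives $\hat P$-equivariant maps
\[
f^+_* j_w^!\cL \rightarrow j^!\cG_w \rightarrow \cG_w.
\]
After tensoring with $\omega_P$, the second map and the composite are isomorphisms in weights $\geq 0$, by Lemma \ref{loc} (1).
Hence so is the first.
Now
\[
[(Z^+_w)_\xi/\hat P] = \cX_H \times_{\cX_{M'}} \cC_{\fs'}.
\]
The dualizing complexes of this stack and of $[Z_\xi/\hat G]$ are both pulled back from that of $\cC_{\fs'}$.
Therefore $j_w^!\cL \otimes \omega_P \cong \cL$.
It remains to push $\cL$ forward along $\cX_H \rightarrow \cX_{M \cap P'} \rightarrow \cX_M$.
Under the first map, the direct image of $\cO$ has weight zero part $\cO$, since the additional coordinates, Koszul generators and Lie algebra cochains all have negative weights.
By base change and the projection formula, the part of weight zero of $\CT_P(\cG_w)$ is $\Eis_{M \cap P'}(\cE_{\fs'})$.
Finally, $Z(\hat M)^\circ$ acts trivially on this sheaf, so the part of $\lambda$-weight zero is $\CT_P^0$.
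\end{proof}

\begin{cor}\label{orth}
We have $\RHom(\cS_\fd,\cS_{\fd'})=0$ unless $\fd$ and $\fd'$ define the same block.
The complex $\RHom(\cS_\fd,\cS_\fd)$ is concentrated in degree zero, and it has a filtration whose graded pieces are free $B$-modules of rank one indexed by $W$.
\end{cor}
\begin{proof}
We have $\RHom(\cS_\fd,\cS_{\fd'}) = \RHom(\cE_\fs,\CT^0_P(\cS_{\fd'}))$.
If this is nonzero, then $M$ contains a conjugate of $M'$.
By Serre duality, $\RHom(\cS_{\fd'},\cS_\fd)$ is also nonzero, so $M$ and $M'$ are conjugate.
The graded pieces in Proposition \ref{geom} are then the $\cE_{w\fs'}$, and we apply Lemma \ref{cuspext}.
\end{proof}

\subsection{Description of the endomorphism algebras}
Fix $\fd=(P,\fs)$.
For a sum $\fn \subset \fg$ of root spaces of $Z(\hat M)^\circ$, define a rational function on $\fs$ by
\[
c(\fn) = \frac{\det(1-q\Phi \mid \fn^I)}{\det(1-\Phi \mid \fn^I)} = \frac{L(0,\fn)}{L(-1,\fn)}.
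\]
Here the $L$-factors are those of the representation of $W_F$ on $\fn$.
For $w \in W$, put $\fn_w=\bar\fu \cap w\fu$ and $c_w=c(\fn_w)$.
Only relevant roots contribute, so $c_{wv}=c_w \cdot w(c_v)$ whenever the lengths of $w$ and $v$ in $W$ add.

\begin{lem}\label{mu}
For a simple reflection $s$, we have $c_s \cdot s(c_s) \sim c^0_s \cdot s(c^0_s)$.
If $\sigma$ is generic, then $s(c_s)=c_s^0$.
\end{lem}
\begin{proof}
The eigenvalues of $\Phi$ on $(\rho \otimes \rho^\vee)^I$ are the $t$-th roots of unity, each occurring once.
For a transposition, this gives $c_s = (1-Qz_{j+1}/z_j)/(1-z_{j+1}/z_j) = s(c_s^0)$.
\par

Let $s$ be a sign change.
Put $y=z_j^{-1}$, and let $\tau \in [\rho]$ be the point with coordinate $y$.
Apart from irrelevant roots, $\fn_s$ is $(\tau \otimes r_\sigma) \oplus R(\tau)$, where $R=\Sym^2$ if the dual classical group is symplectic and $R=\bigwedge^2$ if it is orthogonal.
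The representation $R(\rho_\epsilon)$ has an invariant vector if and only if $\rho_\epsilon$ does not have the type of the dual group.
Put $\kappa_\epsilon=1$ in this case, and $\kappa_\epsilon=0$ otherwise.
Sorting the eigenvalues on $(\tau \otimes \tau)^I$ accordingly, we find
\[
\det(1-u\Phi \mid R(\tau)^I) = \prod_\epsilon (1-\epsilon u^{t/2}y)^{\kappa_\epsilon}
\]
for $u>0$.
Therefore
\[
c_s = \prod_{\epsilon=\pm1} \Bigg[ \left( \frac{1-\epsilon Q^{1/2}y}{1-\epsilon y} \right)^{\kappa_\epsilon}
\prod_a \frac{1-\epsilon Q^{(a+1)/2}y}{1-\epsilon Q^{-(a-1)/2}y} \Bigg],
\]
where $a$ runs over the positive integers such that $\rho_\epsilon \boxtimes S_a$ occurs in the parameter of $\sigma$.
These form an initial part of $2,4,6,\dots$ if $\kappa_\epsilon=1$, and of $1,3,5,\dots$ if $\kappa_\epsilon=0$.
\par

Put $[b]=(1-\epsilon Q^by)(1-\epsilon Q^by^{-1})$, so that $[b] \sim [-b]$.
By Theorem \ref{LLC} (3), the contribution of $\epsilon$ to $c_s \cdot s(c_s)$ is, up to a unit,
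\[
\left( \frac{[1/2]}{[0]} \right)^{\kappa_\epsilon} \prod_a \frac{[(a+1)/2]}{[(a-1)/2]} = \frac{[b_\epsilon]}{[0]}.
\]
This proves the first assertion.
If $\sigma$ is generic, only $a=1$ can occur, and the formula for $c_s$ gives the second.
\end{proof}

\begin{prop}\label{spec.order}
The ring $\cH^\spec_\fd$ is $B$-isomorphic to a Hecke order whose leading coefficients are the functions $c_s$ above.
\end{prop}
\begin{proof}
We use the notation in the proof of Proposition \ref{geom} with $\fd'=\fd$.
Write $\cH=\cH^\spec_\fd$ and $\cR=\CT_P^0(\cS_\fd)$, so that $\cH=\Hom(\cE_\fs,\cR)$.
\par

\emph{Step 1: the generic locus.}
Since $f$ is proper, $B$ is finite over the invariant functions on $Y_G$.
So there is an invariant function $\delta$ on $Y_G$, nonzero on $\fs$, such that $\Phi$ has no eigenvalue $1$ or $q^{-1}$ on $(\fg/\fm)^I$ over the open subset $C^\circ \subset C_\fs$ where $\delta \neq 0$.
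Over $C^\circ$, every lift of $r$ to $\hat P$ is uniquely $\hat U$-conjugate to $r$, and $\Phi-q^{-1}$ is invertible on $\fu^I$.
Hence, where $\delta \neq 0$, the section $\xi$ is transverse to zero, and its zero locus is the smooth affine variety
\[
Z^\circ = \hat G \times^{\hat M} C^\circ.
\]
The normalizer of $\hat M$ is the direct product of the classical factor $\hat G'$ and a group commuting with it.
So $\cL$ is naturally equivariant for the preimage of $W$ in this normalizer.
The automorphisms $[g,c] \mapsto [g\dot w, \dot w^{-1}c]$ of $Z^\circ$ over $X_G$ therefore lift to $\cL$.
They define elements $J_w \in \cH[1/\delta]$ with
\[
J_wJ_v=J_{wv}, \qquad J_wb=w(b)J_w \quad (b \in B).
\]
\par

As $Z^\circ$ is affine, the sets $Z^\circ \cap Z^+_w$ are closed in it and disjoint.
So the filtration of $\cR$ splits after inverting $\delta$, with summands $\cR_w$.
At a point of $Z^\circ \cap Z_w^0$ with $w \in W$, the action of $\hat G$ identifies $(TZ^\circ)^{<0}$ with $\bar\fu$.
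Thus Lemma \ref{loc} (2), applied to $Z^\circ$, gives an isomorphism
\[
e_w \colon \cE_\fs[1/\delta] \rightarrow \cR_w.
\]
Since the above automorphisms of $Z^\circ$ commute with $\hat G$, the element $J_w$ carries $e_1$ to $e_w$.
\par

\emph{Step 2: the leading coefficients.}
Now apply Lemma \ref{loc} (2) to $Z$.
The graded piece of $\cR$ indexed by $w \in W$ is the line bundle $\cL \otimes \cD \otimes \omega_P$ on $Z^0_w \cong C_\fs$.
Here $\cD \otimes \omega_P$ is the determinant of the complex
\begin{equation}\label{cx}
\bar\fu \longrightarrow (TZ)^{<0} \xrightarrow{\ d\xi\ } \cV^{<0},
\end{equation}
placed in degrees $-1,0,1$, whose first map is the infinitesimal action.
By \eqref{tangent}, this complex has a filtration with four graded pieces.
Two of them are given by automorphisms of $\bar\fu/\fn_w$ and of $\fn_w/\fn_w^I$.
The other two are
\[
\fn_w^I \xrightarrow{1-\Phi} \fn_w^I \quad\text{in degrees $-1,0$}, \qquad
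\fn_w^I \xrightarrow{\Phi-q^{-1}} \fn_w^I \quad\text{in degrees $0,1$}.
\]
So the determinant of \eqref{cx} has a global generator, obtained by cancelling equal terms.
Over $C^\circ$ the complex is acyclic, which gives a second generator.
By Lemma \ref{loc} (3), the second one corresponds to $\pm e_w$.
The first is the second multiplied by
\[
\pm\frac{\det(\Phi-q^{-1} \mid \fn_w^I)}{\det(1-\Phi \mid \fn_w^I)} \sim c_w.
\]
Hence the graded piece of $\cH$ indexed by $w$ is $Bc_we_w$.
\par

The first step of the filtration is $Be_1$.
Since $W$ acts faithfully on $B$, this step is the centralizer of $B$ in $\cH$.
It is a ring containing $B$ and free of rank one over it, so it equals $B$.
Thus $e_1 \in B^\times$, and $e_w \in B^\times J_w$.
We conclude that $K \otimes_B \cH = K \rtimes W$, and that $\cH$ has a $B$-basis which is triangular with respect to the $J_w$, with diagonal entries $c_w$.
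\par

\emph{Step 3: generation.}
Let $s$ be simple.
Replacing $\fd$ with an equivalent datum changes none of $Z_\xi$, $J_w$ and $c_w$.
So we may assume that $P$ lies in a parabolic subgroup whose Levi subgroup $L$ has $W \cap (N_L(M)/M)=\{1,s\}$.
The cells in this larger parabolic subgroup form a closed set, and we may list them first.
Step 2 then gives an element $T_s \in \cH \cap (c_sJ_s+K)$.
\par

The products $T_w$ along reduced expressions are triangular for the Bruhat order of $W$, with diagonal entries $c_w$.
They have the same determinant as the basis found in Step 2, so they also form a basis.
Lemma \ref{mu} completes the proof.
\end{proof}

\subsection{Construction of the functors}\label{s.constr}
By Theorem \ref{hei}, Proposition \ref{spec.order} and Lemma \ref{order} (2), there is a $B$-isomorphism
\[
\theta \colon \cH_\fd^\aut \rightarrow \cH_\fd^\spec
\]
for every $\fd$.
We must choose these isomorphisms consistently.
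The centralizer of $B$ in a Hecke order is $B$.
So, on either side, the identification between the algebras of equivalent data is canonical up to conjugation by $B^\times$.
\par

Suppose that $P$ lies in a parabolic subgroup with Levi subgroup $L \supset M$, and let $\fd_L=(P \cap L,\fs)$.
Induction and Eisenstein series give $B$-homomorphisms $\cH_{\fd_L} \rightarrow \cH_\fd$ on the two sides.
By Lemma \ref{order} (4), $\theta$ restricts to a $B$-isomorphism $\theta_L$ for $\fd_L$.
\par

For each self-dual class $[\rho]$ and each supercuspidal representation $\sigma$ of a classical group, choose an isomorphism $\theta_{[\rho],\sigma}$ for the block of $\rho \rtimes \sigma$.
These choices will be specified in \S\S \ref{s.GG}--\ref{s.fib}.
For a sign change $s \in W$, take $L$ as in Step 3 above, with $M$ maximal in $L$.
On both sides, $\cH_{\fd_L}$ is the tensor product of a Laurent polynomial ring and the algebra for $([\rho],\sigma)$.
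We call $\theta$ \textbf{normalized} if, for every sign change, $\theta_L$ is conjugate to $\mathrm{id} \otimes \theta_{[\rho],\sigma}$ under $B^\times$.
By Lemma \ref{order} (3), a normalized $\theta$ exists and is unique up to conjugation by $B^\times$.
Restrictions to Levi subgroups and tensor products of normalized isomorphisms are normalized.

\begin{proof}[Proof of Theorem \ref{main1} (1)--(3)]
By Corollary \ref{orth}, the derived endomorphism algebra of $\cS_\fd$ is an ordinary ring.
So, using normalized isomorphisms, we can define
\[
\LL_G(\pi) = \bigoplus_\fd \cS_\fd \otimes^{L}_{\cH_\fd} \Hom(\Pi_\fd,\pi),
\]
with one datum $\fd$ for each block.
Up to isomorphism, $\LL_G$ does not depend on the choices of $\fd$ and of the normalized $\theta$.
It sends the compact generators $\Pi_\fd$ to the compact objects $\cS_\fd$, and it is an isomorphism on the complexes of morphisms between them, by Corollary \ref{orth}.
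Hence it is fully faithful.
Finitely generated representations have finite resolutions by finitely generated projective ones, so (1) holds.
\par

An invariant function on $Y_G$ pulls back to an invariant function on $Z$.
By contracting with $\lambda$, we see that the latter comes from its restriction to $\cC_\fs$, which is an element of $B^W$.
This gives (2).
\par

Let $P=MU$ now be any parabolic subgroup.
On a block of $M$, the functors $\LL_G \circ \Ind_{\bar P}^G$ and $\Eis_P \circ \LL_M$ preserve colimits.
Each is therefore determined by its value on a progenerator, together with the action of the Hecke algebra on that value.
By transitivity, both values are a sheaf $\cS_\fd$.
Since its derived endomorphism algebra is an ordinary ring, the actions are just ring homomorphisms.
They agree because the restriction of a normalized $\theta$ is normalized.
This proves the first isomorphism in (3).
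\par

By Proposition \ref{geom}, each $\CT^0_P(\cS_\fd)$ lies in the essential image of $\LL_M$.
Taking colimits, so does $\CT_P^0(\LL_G(\pi))$ for every $\pi \in D(G)$.
For $\tau \in D(M)$, we have
\begin{align*}
\RHom(\LL_M\tau, \CT_P^0\,\LL_G\pi)
&\cong \RHom(\Eis_P\,\LL_M\tau, \LL_G\pi) \\
&\cong \RHom(\Ind_{\bar P}^G\tau,\pi) \cong \RHom(\tau,\Jac_P\,\pi).
\end{align*}
The second isomorphism in (3) follows from Yoneda's lemma.
\end{proof}

\subsection{The Gelfand--Graev representation}\label{s.GG}
Call $\fd$ generic if $\sigma$ is generic.
We have $\Hom(\Pi_\fd,\Gamma_G)=\Hom(\Sigma_\fs,\Gamma_M)$.
This $B$-module is free of rank one if $\fd$ is generic, and it is zero otherwise (\cite{BH}; see also \cite[Proposition 3.1]{BS}).
\par

By Theorem \ref{LLC}, the generic supercuspidal representations correspond to the discrete parameters which are trivial on $\SL_2(\C)$.
For generic $\fd$, the stack $\cC_\fs$ is thus a connected component of $\cX_M$, and $\cL=\cO$.
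Splitting off pairs $\rho \oplus \rho^\vee$, we see that every semisimple $r \colon W_F \rightarrow \hat G$ comes from a unique generic block.
Hence $\cX_G$ is the disjoint union of closed subsets $\cX_\fd$ indexed by the generic blocks.
The union is locally finite, so the $\cX_\fd$ are also open.

\begin{proof}[Proof of Theorem \ref{main1} (4)]
Let $\fd$ be generic.
Choose a generator of $\Hom(\Pi_\fd,\Gamma_G)$.
The action on this module identifies $\cH^\aut_\fd$ with a Hecke order preserving $B$.
We claim that this order is $\cH^0$.
By Lemma \ref{order} (1), it suffices to show that its leading coefficient $c^\aut_s$ vanishes at the zeros of $c_s^0$.
Since $\Jac$ preserves Gelfand--Graev representations, we may pass to the Levi subgroup $L$ attached to $s$.
\par

Up to factors not moved by $s$ and a twist, a zero $\tau \in \fs$ of $c^0_s$ is $\rho|\cdot|^{1/2} \boxtimes \rho|\cdot|^{-1/2}$, or $\rho_\epsilon|\cdot|^{b_\epsilon} \boxtimes \sigma$ with $b_\epsilon>0$.
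It is the Jacquet module of a generic irreducible representation: of $\St(\rho,2)$ in the first case, and of a discrete series $\pi(\phi,\one)$ in the second, by Theorem \ref{atobe}.
This representation is a quotient of $\Gamma_L$.
So the maximal ideal of $\tau$ in $B$ is stable under $c^\aut_s(s-1)$.
As $s\tau \neq \tau$, we get $c_s^\aut(\tau)=0$, which proves the claim.
\par

Next we compute $\Hom(\cS_\fd,\cO) = \Hom(\cE_\fs,\CT^0_P(\cO))$.
The map $\cX_M \rightarrow \cX_G$ is \'etale along $C^\circ$, so $Z^\circ$ is finite \'etale over the locus $\delta \neq 0$ in the component $\cX_\fd$.
Its fibres are the $W$-orbits, because the connected centralizer of a point of $C^\circ$ is $Z(\hat M)^\circ$.
Let $v \colon \cS_\fd[1/\delta] \rightarrow \cO[1/\delta]$ be the trace map.
It is fixed by all $J_w$.
Repeat Step 2 of the proof of Proposition \ref{spec.order} for $Y_G$ and $\fg^I$ in place of $Z$ and $\cV$.
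Then $\fn_w$ is replaced with $\bar\fu$, and $e_w$ with a unit multiple of $v$.
We obtain
\[
\Hom(\cS_\fd,\cO) = Bgv, \qquad g=c(\bar\fu).
\]
With the generator $gv$, the ring $\cH_\fd^\spec$ acts as a Hecke order preserving $B$.
By Lemma \ref{mu}, its leading coefficients are
\[
c_s \cdot s(g)/g = s(c_s) = c^0_s.
\]
So this order is also $\cH^0$.
\par

Hence there is a $B$-isomorphism $\theta$ under which $\Hom(\Pi_\fd,\Gamma_G) \cong \Hom(\cS_\fd,\cO)$.
It is unique up to conjugation by $B^\times$, since these modules are faithful and free of rank one over $B$.
For generic $\sigma$, we \emph{choose} $\theta_{[\rho],\sigma}$ to be this isomorphism.
The constant term of $\cO$ is $\bq_*\cO$, whose part of weight zero is $\cO$.
So the restrictions of $\theta$ to Levi subgroups again match the two modules, and $\theta$ is normalized.
\par

It remains to show that $\cO_{\cX_\fd}$ is a direct summand of $\cS_\fd$.
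For then $\cO_{\cX_\fd}=\LL_G(\Gamma')$ for a summand $\Gamma'$ of $\Pi_\fd$, and the module $\Hom(\Pi_\fd,\Gamma')$ shows that $\Gamma'$ is the component of $\Gamma_G$ in this block.
Compose the unit $\cO_{\cX_\fd} \rightarrow \cS_\fd$ with $gv$.
The result is a function on $\cX_\fd$, whose pullback to $\fs$ is $\sum_{w \in W} w(g)$.
In particular, this sum is a Laurent polynomial.
Along any translate of a generic one-parameter subgroup of $\fs$, each eigenvalue of $\Phi$ on $(\fg/\fm)^I$ tends to $0$ or $\infty$, so each $w(g)$ tends to a power of $q$.
The sum is therefore a positive constant.
So the composite is invertible, as required.
\end{proof}

\subsection{Fibres at parameters of good parity}\label{s.fib}
Finally, we prove Theorem \ref{main2}.
Let $G$ be classical and let $\phi$ have good parity.
As $X_G$ is smooth at $\phi$, each $\cS_\fd|_\phi$ has finite-dimensional total cohomology.
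So there is a graded representation $\Theta(\phi)=\bigoplus_i \Theta^i(\phi)$ of $G(F) \times S_\phi$, of finite length in each block, such that
\[
\Hom_G(\Pi,\Theta^i(\phi)) = H^{-i}(\LL_G(\Pi)|_\phi)^*
\]
for all finitely generated projective $\Pi$.
By Theorem \ref{main1} (3) and base change, for such a representation $\Pi$ of $M(F)$ we have
\begin{equation}\label{flag}
\Hom_M(\Pi,\Jac_P\,\Theta^i(\phi)) = H^{-i}(\cB_\phi,\mathrm{gr}^*\LL_M(\Pi))^*.
\end{equation}
By Theorem \ref{main1} (2), this is compatible with the decompositions of the two sides according to semisimple parameters in $\hat M$.
\par

Define the spaces $E_{\rho,x}$ for $\phi$ as in \S \ref{s.sheaf}.
For $x \geq 0$, the map $N_\phi^{2x} \colon E_{\rho,-x} \rightarrow E_{\rho,x}$ is bijective.
So the determinant of every $\phi$-stable subspace has non-negative exponent.
By \eqref{flag} and Casselman's criterion, the composition factors $\pi$ of $\Theta(\phi)$ are tempered.
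They also satisfy $r_\pi=r_\phi$, so they lie in the packet of $\phi$.
Let $\cM(\phi,\eta)$ be the multiplicity of $\pi(\phi,\eta)$ in $\Theta(\phi)$, regarded as a graded representation of the reductive group $S_\phi$.
We shall prove that
\begin{equation}\label{goal}
\cM(\phi,\eta) = \eta, \quad\text{placed in degree zero.}
\end{equation}
This implies $\Theta(\phi)=\bigoplus_\eta \eta \otimes \pi(\phi,\eta)$, and Theorem \ref{main2} follows by taking a projective resolution of $\pi$.

\begin{lem}\label{rec}
The following statements hold for all choices of the $\theta_{[\rho],\sigma}$.
Let $\rho \boxtimes S_{2x+1}$ occur in $\phi$ with multiplicity $m$.
If $m \geq 2$, put $\phi_0=\phi-(\rho \boxtimes S_{2x+1})^{\oplus2}$.
\begin{enumerate}
\item
Let $m=1$ and $x>0$, and let $\phi'$ be as in Theorem \ref{atobe}.
If $\eta$ is the pullback of $\eta'$, then $\cM(\phi,\eta)$ is the pullback of $\cM(\phi',\eta')$.
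\item
Let $m=2$, and let $\eta_\pm$ be the two extensions of an enhancement $\eta_0$ of $\phi_0$.
If \eqref{goal} holds for $(\phi_0,\eta_0)$, then $\cM(\phi,\eta_+) \oplus \cM(\phi,\eta_-) = \eta_+ \oplus \eta_-$, placed in degree zero.
\item
Let $m=3$.
If \eqref{goal} holds for all enhancements of $\phi_0$, then $\cM(\phi,\eta) \neq 0$ for all $\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\tau$ be $\rho|\cdot|^x$ in case (1), and $\St(\rho,2x+1)$ in the other cases.
Let $M=\GL_k \times G'$ be the corresponding Levi subgroup.
Let $\Delta(\pi)$ be the generalized eigenspace of $\Hom_{\GL_k}(\Gamma_{\GL_k},\Jac_P\,\pi)$ attached to $r_\tau$.
The functor $\Delta$ is exact.
Since $\tau$ is the only generic representation with its supercuspidal support, $\Delta(\pi)$ records the composition factors $\tau \boxtimes \pi'$ of $\Jac_P(\pi)$.
By \eqref{flag} and Theorem \ref{main1} (4) for $\GL_k$,
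\[
\Hom_{G'}(\Pi',\Delta\Theta^i(\phi)) = H^{-i}(\cB,h^*\LL_{G'}(\Pi'))^*.
\]
Here $\cB$ is the open and closed part of $\cB_\phi$ where $W_F$ acts on the isotropic subspace $\Lambda$ by $r_\tau$, and $h \colon \cB \rightarrow \cX_{G'}$ is given by $\Lambda^\perp/\Lambda$.
The derived scheme $\cB$ is quasi-smooth of virtual dimension zero, because $X_G$ is smooth at $\phi$.
So it is classical if it is finite.
\par

In case (1), $\Lambda$ is given by a line in the kernel of $N_\phi$ on $E_{\rho,x}$.
Hence $\cB$ is a reduced point, which maps to $\phi'$.
So $\Delta\Theta(\phi)=\Theta(\phi')$, and (1) follows from Theorem \ref{atobe}.
\par

In the other cases, $\Lambda$ is generated by a line in the kernel of $N_\phi^{2x+1}$ on $E_{\rho,-x}$.
This kernel is the $m$-dimensional orthogonal multiplicity space of $\rho \boxtimes S_{2x+1}$.
So the classical scheme underlying $\cB$ is the smooth quadric in $\mathbb{P}^{m-1}$.
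\par

Let $\pi_0=\pi(\phi_0,\eta_0)$.
We have $\Delta(\pi_0)=0$.
Otherwise $\pi_0$ would embed in $\tau \rtimes \pi_1$ with $\pi_1$ tempered (\cite[III.3]{Wa}), and $\phi_0$ would contain $\rho \boxtimes S_{2x+1}$ twice.
In Tadi{\'c}'s formula (\cite[Corollary 2.8]{At2}) for $\Delta(\tau \rtimes \pi_0)$, the mixed terms require $\pi_0$ to supply the exponents $y,y-1,\dots,-x$ with $-x \leq y<x$.
They vanish by Casselman's criterion.
Hence $\Delta(\tau \rtimes \pi_0)=2\pi_0$ in the Grothendieck group.
\par

If $m=2$, Frobenius reciprocity now gives $\Delta(\pi(\phi,\eta_\pm))=\pi_0$.
The scheme $\cB$ consists of two points over $\phi_0$, which are interchanged by $S_\phi$.
So $\Delta\Theta(\phi)$ is induced from $\Theta(\phi_0)$ along a subgroup of index two in $S_\phi$.
This proves (2).
\par

If $m=3$, then $\pi(\phi,\eta)=\tau \rtimes \pi_0$, and the quadric is a conic.
The family $\Lambda^\perp/\Lambda$ is constant on it, since a Borel subgroup of $\SO_3 \subset S_\phi$ acts trivially on the fibre at its fixed point.
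By assumption, $\LL_{G'}(\Pi')$ is a vector bundle near $\phi_0$.
So $h^*\LL_{G'}(\Pi')$ is a vector bundle on $\cB$ which is trivial on the conic.
Every section on the conic lifts to $\cB$, because a curve has no cohomology in degrees above one.
Thus evaluation at a point is surjective, and $\Theta(\phi_0)$ embeds in $\Delta\Theta^0(\phi)$.
This proves (3).
\end{proof}

\begin{lem}\label{norm}
Let $\sigma=\pi(\phi_0,\eta_0)$ be supercuspidal, let $\rho$ be self-dual with $b(\rho,\sigma)=0$, and put $\phi=\phi_0 \oplus \rho^{\oplus2}$.
For exactly one of the two choices of the sign of $\theta_{[\rho],\sigma}$ at $\rho$, the assertion \eqref{goal} holds for both extensions $\eta_\pm$ of $\eta_0$.
If $\sigma$ is generic, this is the choice made in \S \ref{s.GG}.
\end{lem}
\begin{proof}
Take $\rho$ as the base point $z=1$, and let $\fd$ be the datum of $\rho \rtimes \sigma$.
Since $b_+=0$, the ring $\cH^0$ contains $J=(1+Q^{b_-}z)s$.
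The modules $\Hom(\Pi_\fd,\pi(\phi,\eta_\pm))$ are one-dimensional and distinct, so $J$ acts on them by opposite nonzero scalars.
\par

By the definition of $\cE_\sigma$ and \eqref{root}, the assertion \eqref{goal} holds for $(\phi_0,\eta_0)$.
By Lemma \ref{rec} (2), the fibre $\cS_\fd|_\phi$ has dimension two and lies in degree zero.
So $\cS_\fd$ is a vector bundle of rank two near the smooth point $\phi$.
The element $J$ anticommutes with $z-z^{-1}$.
The latter acts invertibly at the nearby parameters $\rho|\cdot|^x \oplus \phi_0 \oplus \rho|\cdot|^{-x}$ with $x \neq 0$, hence on a dense open subset of a neighbourhood of $\phi$.
So the trace of $J$ vanishes at $\phi$.
\par

It follows that each $\pi(\phi,\eta_\pm)$ occurs once in $\Theta(\phi)$.
Thus $\cM(\phi,\eta_\pm)$ is $\eta_\pm$ or $\eta_\mp$.
Changing the sign of $\theta_{[\rho],\sigma}$ at $\rho$, as in Lemma \ref{order} (3), interchanges the two possibilities.
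If $\sigma$ is generic and $\LL_G(\Gamma_G)=\cO$, then $\Hom(\Gamma_G,\Theta(\phi))$ is the trivial character of $S_\phi$.
Hence $\cM(\phi,\one)=\one$.
\end{proof}

We now \emph{choose} all the signs of the $\theta_{[\rho],\sigma}$ according to Lemma \ref{norm}.
They can be chosen independently, by Lemma \ref{order} (3).

\begin{proof}[Proof of Theorem \ref{main2}]
We prove \eqref{goal}, for all ranks at once, by induction on the number of irreducible summands of $\phi$.
Call the passage from $(\phi,\eta)$ to $(\phi',\eta')$ in Lemma \ref{rec} (1) a \emph{move}.
A character of $S_{\phi'}$ is determined by its pullback to $S_\phi$.
So \eqref{goal} holds before a move if and only if it holds after it.
As in M{\oe}glin's construction (\cite[\S 3.4]{At2}), every $(\phi,\eta)$ is obtained by moves from a discrete parameter with the same number of summands.
We may therefore assume that $\phi$ is discrete.
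\par

For each $\rho$, list the summands $\rho \boxtimes S_{a_1},\dots,\rho \boxtimes S_{a_l}$ of $\phi$ with $a_1<\dots<a_l$, together with their signs.
If $a_1$ is even and has the sign $+$, then moves remove this summand, and the induction hypothesis applies.
If this happens for no $\rho$ and all the sequences of signs alternate, then moves lead to a supercuspidal representation, for which \eqref{goal} holds by \eqref{root}.
\par

So suppose that two consecutive summands for some $\rho$ have equal signs.
Let $\eta^*$ be obtained from $\eta$ by reversing both.
Moves make the two summands equal, so Lemma \ref{rec} (2) and the induction hypothesis give
\begin{equation}\label{pairrel}
\cM(\phi,\eta) \oplus \cM(\phi,\eta^*) = \eta \oplus \eta^*.
\end{equation}
It suffices to prove \eqref{goal} for one of $\eta$ and $\eta^*$.
\begin{itemize}
\item
Suppose that $l \geq 3$.
One of the two characters, say $\eta$, has the same sign on the pair and on a neighbouring summand.
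Use moves to make these three summands equal.
By Lemma \ref{rec} (3), $\cM(\phi,\eta)$ is nonzero, and it extends to the centralizer of the new parameter.
Its dimension is at most two, so the subgroup $\SO_3$ acts trivially.
Hence it does not contain $\eta^*$, and it equals $\eta$.
\item
Suppose that $l=2$ and that $a_1$ is even.
Then one of the two characters has the sign $+$ at $a_1$, and this case has been treated.
\end{itemize}
\par

In the remaining case, each $\rho$ either contributes exactly two summands, with odd $a_i$ and equal signs, or has alternating signs, starting with $-$ if $a_1$ is even.
If there are at least two $\rho$ of the first kind, the two relations \eqref{pairrel} give $\cM(\phi,\eta) \subset \eta$.
In the same way $\cM(\phi,\eta^*) \subset \eta^*$, and so equality holds.
If there is exactly one, then moves lead to the situation of Lemma \ref{norm}.
This proves \eqref{goal}, and with it Theorem \ref{main2}.
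\end{proof}

\end{document}
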